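\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\setlist[enumerate]{label=\normalfont(\arabic*),leftmargin=*}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
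\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{The puncturing problem for abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the puncturing problem for abelian varieties over the function field of a complex curve, without extending the field. Given a finitely generated Zariski dense group of sections, those which miss a closed subset of codimension at least two form either an empty or a Zariski dense set, apart from one class of exceptions which we determine exactly. We also show that almost all multiples of a nondegenerate section meet a given reduced divisor transversally outside a fixed finite set of fibres. This extends results on Silverman's conjecture and a theorem of Ulmer--Urz\'ua from sections to arbitrary subvarieties. The proof combines o-minimal point counting with functional transcendence.
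\end{abstract}

\tableofcontents

\section{Introduction}

The puncturing problem of Hassett and Tschinkel \cite{HT} asks whether the density of integral points survives the removal of a closed subset of codimension at least two. Abelian varieties are a basic test case. For them the problem is tied to Silverman's conjectures \cite{Sil04,Sil05} on divisibility sequences, which predict that infinitely many multiples of a suitable point avoid the origin.

Over the function field $K$ of a complex curve $B$, the problem takes the following form. Let $\CA\to B$ be an abelian scheme, and let $\CZ\subseteq\CA$ be a closed subset of codimension at least two. If one section misses $\CZ$, do Zariski densely many? Very general multisections miss $\CZ$, so the substance of the question lies in keeping $K$ fixed.

The known results treat the case where $\CZ$ is a section. The first is the theorem of Ailon and Rudnick \cite{AR} for the torus $\mathbb{G}_m^2$. Products of two elliptic curves were studied by Silverman \cite{Sil04} and by Ghioca--Hsia--Tucker \cite{GHT}, and abelian schemes defined over $\ol{\QQ}$ by Barroero--Capuano--Turchet \cite{BCT}. A companion question asks whether sections meet a divisor transversally. For the zero section of an elliptic surface it was answered by Corvaja--Demeio--Masser--Zannier \cite{CDMZ} and Ulmer--Urz\'ua \cite{UU}.

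For arbitrary subvarieties, the closest results that we know are the recent gcd and $abc$ inequalities of G.~Gao \cite{Gao}. Inequalities of this type, like Vojta's conjecture itself, bound the number of intersections with $\CZ$, or of tangencies with a divisor, by $\varepsilon$ times the height. For the multiple $nP$ of a section $P$ they leave room for $\varepsilon n^2$ such points.

In this article we show that, outside a fixed finite subset of $B$, there are usually none. We deduce a complete answer to the puncturing problem. The results are stated in \S\ref{ss-main}. In \S\ref{ss-setup} we isolate the counting statement behind them, and \S\ref{ss-idea} and \S\ref{ss-diff} describe its proof.

\subsection{The main result}\label{ss-main}

Throughout, $B$ is a smooth connected complex algebraic curve, not necessarily projective, and $K=\CC(B)$. We fix an abelian scheme $\CA\to B$ of relative dimension $g\geq1$ with generic fibre $A$, and identify $A(K)$ with $\CA(B)$. A point $P_0$ of an elliptic curve $E$ over $\ol K$ is called \emph{constant} if it is torsion, or if the pair $(E,P_0)$ comes from $\CC$ by base change.

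\begin{theorem}\label{main}
Let $\Gamma\subseteq A(K)$ be a finitely generated Zariski dense subgroup. The following are equivalent.
\begin{enumerate}
\item For every closed subset $\CZ\subseteq\CA$ of codimension at least $2$, the set
$$\{\gamma\in\Gamma : \gamma(B)\cap\CZ=\emptyset\}$$
is either empty or Zariski dense in $A$.
\item There is no surjective homomorphism $u\colon A_{\ol K}\to E\times E$, with $E$ an elliptic curve over $\ol K$, such that $u(\Gamma)\subseteq(\End(E)P_0)^2$ for a nonconstant point $P_0\in E(\ol K)$.
\end{enumerate}
\end{theorem}

Call $P\in A(K)$ \emph{nondegenerate} if $\ZZ P$ is Zariski dense in $A$. Condition (2) holds if $\Gamma$ contains a nondegenerate point. It also holds if $A_{\ol K}$ has no repeated elliptic factor. It fails for $A=E^2$ and $\Gamma=A(K)$ when $E$ is non-isotrivial of rank one, so the puncturing problem has a negative answer in that case.

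We will deduce Theorem \ref{main} from the following quantitative statement. For a basis $P_1,\dots,P_r$ of a free group of sections, put $|\sum n_iP_i|=\max|n_i|$.

\begin{theorem}\label{count}
Let $\Gamma\subseteq A(K)$ be a free abelian subgroup of finite rank $r$ which contains a nondegenerate point.
\begin{enumerate}
\item Let $\CZ\subseteq\CA$ be closed of codimension at least $2$. There is a finite set $S\subseteq B$ such that, for every $\varepsilon>0$,
$$\#\{\gamma\in\Gamma : |\gamma|\leq N,\ \gamma(t)\in\CZ\text{ for some }t\notin S\}=O_\varepsilon(N^{r-1+\varepsilon}).$$
\item Let $\CD$ be a reduced effective divisor on $\CA$. There is a finite set $S\subseteq B$ such that, for every $\varepsilon>0$,
$$\#\{\gamma\in\Gamma : |\gamma|\leq N,\ \ord_t\,\gamma^*\CD\geq2\text{ for some }t\notin S\}=O_\varepsilon(N^{r-1+\varepsilon}).$$
\end{enumerate}
\end{theorem}

No assumption is made on the trace of $A$ or on the field of definition of the data. The case $r=1$ gives the analogue of Silverman's conjecture for an arbitrary $\CZ$, with positive density.

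\begin{corollary}\label{silverman}
Let $P\in A(K)$ be nondegenerate, and let $\CZ\subseteq\CA$ be closed of codimension at least $2$. Suppose that $Q\in A(K)$ misses $\CZ$. Then there is an integer $M\geq1$ such that $Q+nMP$ misses $\CZ$ for all but $O_\varepsilon(N^\varepsilon)$ integers $n$ with $|n|\leq N$.
\end{corollary}

\begin{proof}
After translating $\CZ$ we have $Q=0$. Take $S$ from Theorem \ref{count}(1) for $\Gamma=\ZZ P$. For $t\in S$, the set $\{n : nP(t)\in\CZ\}$ is a finite union of points and arithmetic progressions by Theorem \ref{faltings}, and it does not contain $0$. Let $M$ be a common multiple of the moduli of all these progressions. Then $M\ZZ$ meets each of these sets in finitely many elements.
\end{proof}

\begin{remark}
For $r=1$, the Zilber--Pink conjecture suggests that the exceptional set in Theorem \ref{count}(1) is finite. We do not prove this, and we make no claim over number fields.
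\end{remark}

\subsection{Basic setups}\label{ss-setup}

The two parts of Theorem \ref{count} are proved together. Let $\CX\subseteq\CA$ be either
\begin{itemize}
\item a closed subset of codimension at least $2$ (\emph{case Z}), or
\item a prime divisor dominating $B$ (\emph{case D}).
\end{itemize}
A local holomorphic section $\sigma$ of $\CA$ is \emph{bad at} $t$ if $\sigma(t)\in\CX$ in case Z, and if $\ord_t\,\sigma^*\CX\geq2$ in case D.

If a multiple of a point is nondegenerate, so is the point. Hence $\Gamma$ has a basis $P_1,\dots,P_r$ in which $P=P_1$ is nondegenerate. A change of basis only affects the implied constants in Theorem \ref{count}. We cut $\Gamma$ into the lines $Q+\ZZ P$, where $Q$ runs through $\Gamma'=\ZZ P_2+\dots+\ZZ P_r$. The main task is Proposition \ref{line}. It says that on each line, apart from $O(N^\varepsilon)$ sections and those contained in $\CX$, all bad sections of size at most $N$ are accounted for by $O(N^\varepsilon)$ translates of abelian subvarieties lying in fibres of $\CX$.

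\subsection{Key idea: counting in a linear family}\label{ss-idea}

\noindent\textbf{Linearization}\medskip

\noindent Locally on $B$, let $z$ be a logarithm of $P$ and let $\omega_1,\dots,\omega_{2g}$ be a basis of periods. The multiples of $P$ belong to the family of holomorphic curves
$$t\longmapsto\exp\Big(nz(t)+\sum_j m_j\omega_j(t)\Big),\qquad (n,m)\in\RR\times\RR^{2g}.$$
The parameters of the bad curves form a definable set, and we wish to count its integer points.\medskip

\noindent\textbf{Tangency}\medskip

\noindent On the universal vector extension of $\CA$, the curves with a given $n$ lift to integral curves of one algebraic vector field. Tangency to a divisor thus becomes an algebraic condition of codimension two, and cases Z and D look alike.\medskip

\noindent\textbf{Counting}\medskip

\noindent As in the method of Pila and Zannier \cite{PZ}, the integer points lie on $O(N^\varepsilon)$ semialgebraic pieces. If the bad point $t$ moves along such a piece, the Ax--Schanuel theorem normally allows only one algebraic condition, whereas we have two. If $t$ is fixed, we are inside a single abelian variety, where the piece gives a coset. The usual Galois lower bounds do not enter this argument. This is why it applies to subvarieties of any dimension, and also why it gives $O(N^\varepsilon)$ rather than finiteness.

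\subsection{Two technical difficulties}\label{ss-diff}

\noindent\textbf{Constant parts}\medskip

\noindent When $P$ has a constant component, there can be semialgebraic pieces on which $t$ moves. We show that such a piece satisfies a polynomial identity in $n$ whose leading coefficient is irrational. It therefore contributes a bounded number of integers; see Lemma \ref{key} and \S\ref{ss-step2}.\medskip

\noindent\textbf{Groups without a nondegenerate point}\medskip

\noindent A Zariski dense group need not contain a nondegenerate point. For Theorem \ref{main} we then work inside the abelian subscheme generated by a general element. We must control the divisors that $\CZ$ cuts out on this subscheme, and this is where condition (2) appears; see \S\ref{ss-punct}.

\subsection{Notations and terminology}

Points of $B$ are complex points, and $\CX_t$ is the fibre of $\CX$ over $t$. We put $\ord_t\,\sigma^*\CD=\infty$ if the image of $\sigma$ lies in $\CD$. A \emph{coset} in an abelian variety is a translate of an abelian subvariety.

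For a point $\gamma$ of an abelian variety, $\gen\gamma$ is the identity component of the Zariski closure of $\ZZ\gamma$. It does not change when $\gamma$ is replaced by a nonzero multiple, so it is defined for $\gamma\in\Gamma_\QQ=\Gamma\otimes\QQ$. A property holds for \emph{general} $\gamma\in\Gamma_\QQ$ if it holds outside the zero set of a nonzero polynomial on $\Gamma_\QQ$.

Over a simply connected open set $U\subseteq B$, a basis $\omega_1,\dots,\omega_{2g}$ of the period lattice gives a real analytic map
$$e\colon U\times\RR^{2g}\longrightarrow\CA,\qquad e(t,b)=\exp\Big(\sum_j b_j\omega_j(t)\Big).$$
We call $b$ the \emph{Betti coordinates} of $e(t,b)$. A section has real analytic Betti coordinates $U\to\RR^{2g}$, unique up to $\ZZ^{2g}$. Endomorphisms of $\CA$ act on Betti coordinates by integer matrices. We use the same terms over bases of higher dimension.

\emph{Definable} means definable in the o-minimal structure $\RR_{\rm an,exp}$. This structure has analytic cell decomposition \cite{DM}.

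\section{Cosets and torsion values}\label{s-cosets}

This section collects the results used to control individual fibres. In \S\ref{ss-cosets} we recall three theorems on subvarieties of abelian varieties. In \S\ref{ss-torsion} we construct the finite set $S$.

\subsection{Cosets in subvarieties}\label{ss-cosets}

Let $G$ be a polarized abelian variety over an algebraically closed field of characteristic $0$, and let $X\subseteq G$ be closed.

\begin{theorem}[Faltings \cite{Fal}]\label{faltings}
If $\Lambda$ is a finitely generated subgroup of $G$, then $X\cap\Lambda$ is a finite union of translates of subgroups of $\Lambda$.
\end{theorem}

In particular, every infinite set of multiples of a nondegenerate point is Zariski dense.

\begin{theorem}[Bogomolov \cite{Bog}; see also \cite{BZ}]\label{bogomolov}
If $a+H$ is maximal among the cosets contained in $X$, then $\deg H$ is bounded in terms of $\dim G$, $\deg G$ and the degrees of the components of $X$. In particular, only finitely many $H$ occur.
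\end{theorem}

\begin{theorem}[{Kirby \cite[Theorem 4.6]{Kir}}]\label{kirby}
Suppose that $X$ is irreducible. There is a finite set $\CL$ of proper abelian subvarieties of $G$ with the following property. If $H$ is an abelian subvariety and $Y$ is a component of $X\cap H$ with
$$\dim Y>\dim X+\dim H-\dim G,$$
then $Y$ lies in a translate of a member of $\CL$.
\end{theorem}

\subsection{Torsion values}\label{ss-torsion}

We use the relative Manin--Mumford theorem for curves. Over $\ol\QQ$ it is due to Masser and Zannier \cite{MZ}. Over $\CC$ it is a special case of the theorem of Z.~Gao and Habegger \cite{GH}.

\begin{theorem}\label{rmm}
A nondegenerate section of an abelian scheme of relative dimension at least $2$ over a complex curve takes a torsion value at only finitely many points.
\end{theorem}

\begin{lemma}\label{special}
Let $\CX\subseteq\CA$ be any closed subset, and let $P$ be nondegenerate. There are only finitely many $t\in B$ for which $\CX_t$ has a maximal coset $a+H$ such that $\dim H\leq g-2$ and $P(t)$ is torsion modulo $H$.
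\end{lemma}

\begin{proof}
By Theorem \ref{bogomolov}, the degree of $H$ for a fixed polarization of $\CA$ is bounded independently of $t$. Abelian subvarieties of bounded degree in the fibres of $\CA$ are parametrized by a $B$-scheme of finite type with finite fibres. Hence there are finitely many dominant maps of smooth curves $B_i\to B$, and abelian subschemes $\CH_i\subseteq\CA_{B_i}$ of codimension at least $2$, such that for all but finitely many $t$ each $H$ in question is a fibre of some $\CH_i$. The image of $P$ in $\CA_{B_i}/\CH_i$ is nondegenerate. We conclude by Theorem \ref{rmm}.
\end{proof}

Before treating cosets of codimension one, we record the definability of Betti coordinates. The curve $B$ has a finite cover by simply connected definable open sets $U$. By Peterzil and Starchenko \cite{PS}, $U$ has a finite partition into connected definable pieces over each of which, for a suitable continuous period basis, $e$ is definable on bounded sets of Betti coordinates. On each piece, that basis differs from a fixed basis over $U$ by a constant integer matrix. Therefore $e$ is definable on $U\times[-c,c]^{2g}$ for every $c>0$. If $\beta$ denotes the Betti coordinates of an algebraic section, it follows that the fractional part of $\beta$ is definable. It differs from $\beta$ by a constant on each cell where it is continuous. Thus $\beta$ is definable and bounded on $U$.

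The next lemma is due to \cite{CDMZ,UU}. We include a short proof.

\begin{lemma}\label{elliptic}
Let $P$ be a non-torsion section of an elliptic scheme over $B$. There are only finitely many $t\in B$ at which some nonzero multiple of $P$ is tangent to the zero section.
\end{lemma}

\begin{proof}
Work on one of the sets $U$, and let $\beta$ be the Betti coordinates of $P$. At a point of tangency, $\beta(t)\in\QQ^2$ and ${\rm d}\beta_t=0$. The definable set $\{{\rm d}\beta=0\}$ has finitely many connected components, and $\beta$ is constant on each of them. So only finitely many rational values occur. Since $P$ is not torsion, each is taken at finitely many points.
\end{proof}

\section{Bad sections on a line}\label{s-line}

We keep the notation $\CX,P,\Gamma'$ of \S\ref{ss-setup}. Let $\CA^\natural\to\CA$ be the universal vector extension. It is an affine bundle over $\CA$, and $\dim\CA^\natural=2g+1$. In this section we make the following assumptions, which can be achieved by passing to a finite cover of $B$ and removing finitely many points:
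\begin{enumerate}[label=(\alph*)]
\item $\End(A)=\End(A_{\ol K})$;
\item $B$ is affine and has a nowhere vanishing algebraic vector field $\partial$;
\item the vector bundle $\Lie(\CA^\natural/B)$ is trivial.
\end{enumerate}

\begin{proposition}\label{line}
For every $\varepsilon>0$ there is $c>0$ with the following property. Let $N\geq1$, and let $Q\in\Gamma'$ satisfy $|Q|\leq N$. Consider the integers $n$ with $|n|\leq N$ such that $Q+nP$ is bad at some point of $B$ and is not contained in $\CX$. They are covered by at most $cN^\varepsilon$ sets $I\subseteq\ZZ$, each of one of the following kinds:
\begin{enumerate}
\item $\#I\leq4g^2$;
\item there are $t\in B$ and a coset $C\subseteq\CX_t$ such that, for all $n\in I$, the section $Q+nP$ is bad at $t$ and $Q(t)+nP(t)\in C$.
\end{enumerate}
\end{proposition}

The tools are recalled in \S\ref{ss-prelim}, and the transcendence statement is proved in \S\ref{ss-key}. The proof of the proposition occupies \S\ref{ss-step1} and \S\ref{ss-step2}.

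\subsection{Preliminaries in o-minimality and transcendence}\label{ss-prelim}

\noindent\textbf{Blocks}\medskip

\noindent A \emph{block} of dimension $d$ is a connected definable subset of a Euclidean space which is a $C^1$ manifold of dimension $d$ and is contained in a semialgebraic set of dimension $d$. We use Pila's refinement of the Pila--Wilkie theorem.

\begin{theorem}[{\cite[Theorem 3.6]{Pila}}]\label{pila}
Let $(\Sigma_q)_q$ be a definable family of subsets of $\RR^k$, and let $\varepsilon>0$. There are a constant $c$ and finitely many definable families of blocks with the following property. For all $q$ and all $N\geq1$, the rational points of $\Sigma_q$ of height at most $N$ are covered by at most $cN^\varepsilon$ blocks from these families, each contained in $\Sigma_q$.
\end{theorem}

\noindent\textbf{Logarithms on the universal vector extension}\medskip

\noindent Let $\CG\to T$ be an abelian scheme of relative dimension $h$ over a smooth irreducible complex variety. The bundle $\Lie(\CG^\natural/T)$ is the relative de Rham homology, and the kernel of its exponential map is the lattice $H_1(\CG_s,\ZZ)$. Over a simply connected open set $U\subseteq T$, a basis of this lattice turns the exponential into a holomorphic map
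$$\tilde e\colon U\times\CC^{2h}\longrightarrow\CG^\natural.$$
The kernel $F_s$ of $\CC^{2h}\to\Lie(\CG_s)$ is a complex subspace complementary to $\RR^{2h}$. The image of $\tilde e(s,y)$ in $\CG$ has as Betti coordinates the real vector congruent to $y$ modulo $F_s$. The local sections $s\mapsto\tilde e(s,y)$ with $y$ constant are the horizontal sections of an algebraic connection on $\CG^\natural$. See \cite[\S\S5--6]{Bost} for these facts.

Let $\tilde\sigma$ be an algebraic section of $\CG^\natural$, lifting a section $\sigma$ of $\CG$. Suppose that an algebraic frame of $\Lie(\CG^\natural/T)$ is given. Locally, let $\Omega\in\GL_{2h}(\CC)$ express this frame in the lattice basis, and choose a holomorphic logarithm $\zeta\in\CC^{2h}$ of $\tilde\sigma$. Analytic continuation acts by transformations
$$(\Omega,\zeta)\longmapsto(\rho\Omega,\rho\zeta+w),\qquad (w,\rho)\in\ZZ^{2h}\rtimes\GL_{2h}(\ZZ).$$
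Let $G\subseteq\CC^{2h}\rtimes\GL_{2h}(\CC)$ be the Zariski closure of this monodromy group, and put $R=G\cap\CC^{2h}$. Then $R$ is a linear subspace. Let $\CP\subseteq T\times\GL_{2h}\times\CC^{2h}$ be the Zariski closure of the graph of the multivalued function $(\Omega,\zeta)$. This is the period torsor of the one-motive $[\ZZ\to\CG]$ defined by $\sigma$.

\begin{theorem}[Ax--Schanuel; Bakker--Tsimerman \cite{BT}]\label{as}
The variety $\CP$ is a principal $G$-bundle over $T$. Suppose that a connected complex submanifold of dimension $d$ of the graph of $(\Omega,\zeta)$ has Zariski dense image in $T$. Then its Zariski closure in $\CP$ has dimension at least $d+\dim G$.
\end{theorem}

We also use the classical statement for a single abelian variety.

\begin{theorem}[Ax \cite{Ax}]\label{ax}
Let $A_0$ be a complex abelian variety, and let $W\to\Lie(A_0)$ be a morphism from an irreducible algebraic variety. The image under $\exp$ of any nonempty Euclidean open subset of $W$ has a coset as its Zariski closure.
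\end{theorem}

The following description of $R$ goes back to Manin and Andr\'e \cite{Andre}.

\begin{lemma}\label{andre}
There is an abelian subscheme $\CR\subseteq\CG$ with $R=H_1(\CR_s,\CC)$. The image of $\sigma$ in $\CG/\CR$ has locally constant Betti coordinates.
\end{lemma}

\begin{proof}
The group $G/R$ is the algebraic monodromy group of $\CG$, which is reductive by \cite{Del}. So $R$ is the unipotent radical of $G^\circ$. It is defined over $\QQ$ and stable under monodromy. By \cite[Theorem 1]{Andre}, the generic Mumford--Tate group of the one-motive normalizes $G^\circ$, and hence $R$. Thus $R$ is a sub-variation of Hodge structure, which gives $\CR$.

Let $\mathbb M$ be the rational variation of mixed Hodge structure of $[\ZZ\to\CG/\CR]$. Its monodromy factors through the reductive group $G/R$. Hence its invariant part surjects onto the quotient $\QQ(0)$ of $\mathbb M$. By the theorem of the fixed part \cite{SZ}, the invariant part is a constant variation of mixed Hodge structure. Its weights lie in $\{-1,0\}$, so it contains a real class in $F^0$ lifting $1\in\QQ(0)$. In each fibre of $\mathbb M$ there is exactly one such class, and up to sign its coordinates are the Betti coordinates of $\sigma$ modulo $\CR$. These are therefore locally constant.
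\end{proof}

\subsection{A key lemma}\label{ss-key}

Since $B$ is affine, $P$ lifts to a section $\wt P$ of $\CA^\natural$. Fix a simply connected open set $U\subseteq B$. Let $\beta\colon U\to\RR^{2g}$ be Betti coordinates of $P$, and let $z\colon U\to\CC^{2g}$ be the logarithm of $\wt P$ with $z(t)\equiv\beta(t)$ modulo $F_t$.

Write $v=(n,m)$ for a point of $\CC\times\CC^{2g}$. Let $W\subseteq\CC\times\CC^{2g}$ be an irreducible algebraic variety on which $n$ is not constant. Let $W_0$ be a nonempty connected Euclidean open subset of its smooth locus, and let $\tau\colon W_0\to U$ be a nonconstant holomorphic map. For $v\in W_0$ put
\begin{equation}\label{xv}
y(v)=nz(\tau(v))+m,\qquad \tilde x(v)=\tilde e(\tau(v),y(v))\in\CA^\natural.
\end{equation}
Let $b(v)$ be the real vector congruent to $y(v)$ modulo $F_{\tau(v)}$. When $v$ is real,
\begin{equation}\label{bv}
b(v)=n\beta(\tau(v))+m.
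\end{equation}

\begin{lemma}\label{key}
Let $\CY\subseteq\CA^\natural\times\BA^1$ be a closed subset whose fibre $\CY_n$ has codimension at least $2$ in $\CA^\natural$ for all but finitely many $n\in\CC$. Suppose that $\tilde x(v)\in\CY_n$ for all $v=(n,m)\in W_0$.

Then there are an integer $0\leq k<4g^2$ and $\lambda_0,\dots,\lambda_k\in\End(A)$, with $\lambda_k\neq0$, such that the vectors
$$c_j=\lambda_jb(v)-\lambda_{j-1}\beta(\tau(v)),\qquad 0\leq j\leq k+1,$$
are independent of $v\in W_0$. Here $\lambda_{-1}=\lambda_{k+1}=0$.
\end{lemma}

\begin{proof}
Put $d=\dim W$. Let $T$ be the smooth locus of the Zariski closure of $\{(v,\tilde x(v)):v\in W_0\}$ in $W\times\CA^\natural$. It is irreducible, and it dominates both $W$ and $B$. Since $n$ is not constant on $W$, the hypothesis on $\CY$ gives
\begin{equation}\label{upper}
\dim T\leq d+2g-1.
\end{equation}
The pullback of $\CA^\natural$ to $T$ has two sections: $\wt P$, and the tautological section $\tilde x$. Apply \S\ref{ss-prelim} to $\CG=\CA_T\times_T\CA_T$ and $\tilde\sigma=(\wt P,\tilde x)$. Write $\zeta=(z,y)$, and choose the branch given by \eqref{xv}. We obtain $G$, $\CP$, $\CR$ and $R\subseteq\CC^{2g}\oplus\CC^{2g}$. For $n\in\CC$, define
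$$\ell_n\colon R\longrightarrow\CC^{2g},\qquad \ell_n=\pr_2-n\,\pr_1.$$

\noindent\textbf{Step 1.} We claim that no $\ell_n$ is surjective. Otherwise $\ell_n$ is surjective for all but finitely many $n$, hence for the value of $n$ at a general point $s\in T$. The map
$$\CP_s\longrightarrow\CC^{2g},\qquad(\Omega,z,y)\longmapsto y-nz$$
is equivariant for $R$, which acts transitively on the target through $\ell_n$. So all its fibres have dimension $\dim G-2g$.

After removing a proper analytic subset, $W_0$ embeds in the graph of $(\Omega,\zeta)$ with Zariski dense image in $T$. By \eqref{xv}, it satisfies the algebraic equation $y-nz=m$. Its Zariski closure in $\CP$ therefore has dimension at most $\dim T+\dim G-2g$. By Theorem \ref{as}, this dimension is at least $d+\dim G$. Hence $\dim T\geq d+2g$, contrary to \eqref{upper}.\medskip

\noindent\textbf{Step 2.} For each integer $n$, the image of $\CR$ under $\pr_2-n\,\pr_1$ is thus a proper abelian subscheme of $\CA_T$. By Poincar\'e reducibility it is killed by a nonzero endomorphism. Since $T$ dominates $B$, assumption (a) gives $\End(\CA_T)=\End(A)$. Consequently the linear map
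$$\End(A)\otimes\QQ\longrightarrow\Hom_\QQ(H_1(\CR_s,\QQ),\QQ^{2g}),\qquad \lambda\longmapsto\lambda\,\pr_2-n\lambda\,\pr_1$$
has a nonzero kernel for every $n\in\ZZ$. It therefore has a nonzero kernel over the field $\QQ(n)$.

The entries of its matrix have degree at most one in $n$, and its source has dimension at most $4g^2$. By Cramer's rule, the kernel contains a polynomial $\lambda_0+\lambda_1n+\dots+\lambda_kn^k$ with $k<4g^2$ and $\lambda_k\neq0$. We may clear denominators, so that $\lambda_j\in\End(A)$. Comparing coefficients of $n^j$, we find that
$$\lambda_j\,\pr_2-\lambda_{j-1}\,\pr_1\colon\CG\longrightarrow\CA_T$$
kills $\CR$ for $0\leq j\leq k+1$. By Lemma \ref{andre}, the image of $\sigma$ under this map has locally constant Betti coordinates. So $c_j$ is constant on a nonempty open subset of $W_0$. It is real analytic, hence constant on $W_0$.
\end{proof}

\subsection{Step 1: covering by analytic cells}\label{ss-step1}

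We begin the proof of Proposition \ref{line}. It suffices to treat the sections which are bad at a point of one simply connected definable open set $U\subseteq B$. Let $\beta=\beta_1,\beta_2,\dots,\beta_r$ be the Betti coordinates of $P_1,\dots,P_r$ on $U$. They are definable and bounded by \S\ref{ss-torsion}.

For $q=(q_2,\dots,q_r)\in\RR^{r-1}$ and $v=(n,m)\in\RR\times\RR^{2g}$, put
$$b_{q,v}(t)=n\beta(t)+\sum_{i\geq2}q_i\beta_i(t)+m,\qquad \sigma_{q,v}(t)=e(t,b_{q,v}(t)).$$
The section $\sigma_{q,v}$ is holomorphic on $U$, being the exponential of a linear combination of logarithms and periods with constant coefficients. Define
$$\Sigma_q=\{v : \text{for some } t\in U,\ b_{q,v}(t)\in[0,1]^{2g}\text{ and }\sigma_{q,v}\text{ is bad at }t\}.$$
Badness at $t$ is an algebraic condition on the value and the first derivative at $t$. Hence $(\Sigma_q)_q$ is a definable family. Choose such a point $t=\tau(q,v)$ definably. After partitioning the family into finitely many definable families and treating each separately, we may assume that $\tau$ is continuous.

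Now let $Q=\sum_{i\geq2}q_iP_i$ with $|Q|\leq N$, and write $\tau(v)=\tau(q,v)$. Suppose that $|n|\leq N$ and $Q+nP$ is bad at a point of $U$. Since the $\beta_i$ are bounded, there is $m\in\ZZ^{2g}$ of size $O(N)$ with $(n,m)\in\Sigma_q$. By Theorem \ref{pila}, all these integer points lie in $O_\varepsilon(N^\varepsilon)$ blocks contained in $\Sigma_q$.

Apply analytic cell decomposition to the finitely many families of blocks, with $q$ as an additional parameter, and to the function $\tau$. Each block in $\Sigma_q$ is cut into a bounded number of analytic cells on which $\tau$ is analytic. A block is a manifold, so its cells of top dimension have dense union. We have proved the following.

\begin{lemma}\label{cells}
There are $O_\varepsilon(N^\varepsilon)$ connected real analytic manifolds $\Delta\subseteq\Sigma_q$ such that:
\begin{enumerate}
\item each $\Delta$ lies in a semialgebraic set of the same dimension, and $\tau|_\Delta$ is analytic;
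\item the closures $\ol\Delta$ of the sets $\Delta$ in $\Sigma_q$ contain all the integer points considered above.
\end{enumerate}
The implied constant does not depend on $Q$.
\end{lemma}

\subsection{Step 2: integer points on one cell}\label{ss-step2}

\noindent\textbf{Badness has codimension two}\medskip

\noindent Let $\wt\CX\subseteq\CA^\natural$ be the inverse image of $\CX-Q$. In case Z, put $\CY=\wt\CX\times\BA^1$.

In case D, $\wt\CX$ is a prime divisor. Let $\xi_0$ be the horizontal lift of $\partial$ to $\CA^\natural$. The difference between ${\rm d}\wt P(\partial)$ and $\xi_0$ along $\wt P$ is the section $\partial z$ of $\Lie(\CA^\natural/B)$, which is therefore algebraic. We view it as an invariant vertical vector field. For $n\in\CC$, put
$$\xi_n=\xi_0+n\,\partial z.$$
This is an algebraic vector field on $\CA^\natural$. Its integral curves over $U$ are the sections $t\mapsto\tilde e(t,nz(t)+m)$. Define $\CY\subseteq\CA^\natural\times\BA^1$ by the equations
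$$f=\xi_nf=0,$$
where $f$ is a local equation of $\wt\CX$.

Suppose that $\CY_n=\wt\CX$ for two values of $n$. Then every $\xi_n$ is tangent to $\wt\CX$. Hence the integral curve $n\wt P$ is either disjoint from $\wt\CX$ or contained in it, for each $n\in\ZZ$. In this situation the set of integers in Proposition \ref{line} is empty.

So in both cases we may assume that $\CY_n$ has codimension at least $2$ for all but at most one $n$. For real $v=(n,m)$, the section $t\mapsto\tilde e(t,nz(t)+m)$ lifts $\sigma_{q,v}-Q$. Therefore
\begin{equation}\label{inY}
\tilde e\big(\tau(v),\,nz(\tau(v))+m\big)\in\CY_n\qquad\text{for all }v\in\Sigma_q.
\end{equation}

\noindent\textbf{The contribution of a cell}\medskip

\noindent Fix $\Delta$ as in Lemma \ref{cells}. Let $I$ be the set of first coordinates of the integer points of $\ol\Delta$. To finish the proof of Proposition \ref{line}, we show that $I$ is of kind (1) or (2). If $n$ is constant on $\Delta$, then $\#I\leq1$. We assume from now on that it is not.

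Let $W$ be the Zariski closure of $\Delta$ in $\CC\times\CC^{2g}$. By Lemma \ref{cells}(1), $W$ is irreducible and $\dim_\CC W=\dim_\RR\Delta$. Near a general point of $\Delta$, the variety $W$ is smooth and is a complexification of $\Delta$. So $\tau$ extends to a holomorphic map $W_0\to U$ on a small connected neighbourhood $W_0\subseteq W$ of such a point. By the identity theorem, \eqref{inY} holds on $W_0$.

Suppose first that $\tau$ is constant on $\Delta$, with value $t$. By Theorem \ref{ax}, the Zariski closure of the image of $W_0$ in $\CA_t$ under $v\mapsto\tilde e(t,nz(t)+m)$ is a coset. Call its translate by $Q(t)$ the coset $C$. By \eqref{inY} we have $C\subseteq\CX_t$. Now $\sigma_{q,v}(t)\in C$ on a nonempty open subset of $\Delta$, hence on $\Delta$ by analyticity, and hence on $\ol\Delta$. By continuity, $\tau=t$ on $\ol\Delta$. Thus $I$ is of kind (2).

Suppose next that $\tau$ is not constant on $\Delta$. Then it is not constant on $W_0$, and Lemma \ref{key} applies. By \eqref{bv}, on a nonempty open subset of $\Delta$ we have
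$$c_j=\lambda_j\big(n\beta(\tau(v))+m\big)-\lambda_{j-1}\beta(\tau(v)),\qquad0\leq j\leq k+1.$$
Multiply by $n^j$ and sum over $j$. The terms involving $\beta$ cancel, and we obtain
\begin{equation}\label{poly}
\sum_{j=0}^{k+1}c_jn^j=\Big(\sum_{j=0}^{k}\lambda_jn^j\Big)m.
\end{equation}
This polynomial identity holds on $\Delta$ by analyticity, and hence on $\ol\Delta$. So the left side of \eqref{poly} lies in $\ZZ^{2g}$ for every $n\in I$.

If $\#I\geq k+2$, Lagrange interpolation shows that all the $c_j$ are rational. But
$$c_{k+1}=-\lambda_k\beta(\tau(v))\qquad\text{for all }v\in W_0,$$
and $\tau(W_0)$ is open. Thus $\lambda_kP$ would be torsion. This is impossible, because $\lambda_k\neq0$ and $P$ is nondegenerate. Hence $\#I\leq k+1\leq4g^2$, and $I$ is of kind (1). This proves Proposition \ref{line}.\qed

\section{Proof of the main theorem}

We first combine the two preceding sections to prove Theorem \ref{count}. We then deduce Theorem \ref{main}.

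\subsection{Proof of Theorem \ref{count}}

We may remove finitely many points from $B$ by adding them to $S$. We may also pass to a finite cover of $B$, which becomes \'etale after such a removal. In particular, we may assume (a)--(c) of \S\ref{s-line}.

In part (2), we may further assume that every component of $\CD$ dominates $B$, and that all its geometric fibres, including the generic one, are irreducible. Part (1) takes care of the sections which pass through the intersection of two components. So it is enough to treat each component separately. We are now in case Z or case D. In case Z we shrink $B$ so that every $\CX_t$ has codimension at least $2$ in $\CA_t$.

We claim that, after removing finitely many more points from $B$, every set $I$ of kind (2) in Proposition \ref{line} has at most one element. The points removed will not depend on $Q$.

Suppose first that we are in case Z, or in case D with the geometric generic fibre of $\CX$ not a coset. In the latter case the stabilizer of $\CX_t$ has dimension at most $g-2$ for all but finitely many $t$, and we remove the others. Then every coset in every $\CX_t$ has codimension at least $2$. Remove also the finite set of Lemma \ref{special}. Let $t,C,I$ be as in Proposition \ref{line}(2), and let $a+H$ be a maximal coset of $\CX_t$ containing $C$. If $n,n'\in I$, then $(n-n')P(t)\in H$. By the choice of the removed set, $n=n'$.

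In the remaining case, $\CX$ is the inverse image of a section $s$ under a smooth homomorphism $\pi\colon\CA\to\CE$ onto an elliptic scheme. The section $\pi(P)$ is not torsion. Remove the finite set given for it by Lemma \ref{elliptic}. If $n,n'\in I$, then $\pi(Q+nP)$ and $\pi(Q+n'P)$ are both tangent to $s$ at $t$. So $(n-n')\pi(P)$ is tangent to the zero section at $t$, and again $n=n'$. This proves the claim.

By Proposition \ref{line}, each line $Q+\ZZ P$ now contains $O_\varepsilon(N^\varepsilon)$ bad sections of size at most $N$ which do not lie in $\CX$. There are $O(N^{r-1})$ lines to consider. Finally, by Theorem \ref{faltings}, the sections lying in $\CX$ form finitely many translates of subgroups of $\Gamma$. These subgroups have infinite index, as $\Gamma$ is Zariski dense. They contribute $O(N^{r-1})$ sections.\qed

\subsection{Proof of Theorem \ref{main}}\label{ss-punct}

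We need a lemma on groups all of whose cyclic subgroups have small closure.

\begin{lemma}\label{rankone}
Let $A'$ be an abelian variety over $\ol K$ of dimension $h\geq2$, and let $\Lambda\subseteq A'(\ol K)$ be a finitely generated Zariski dense subgroup. Then one of the following holds:
\begin{enumerate}
\item $\dim\gen\gamma\geq2$ for general $\gamma\in\Lambda_\QQ$;
\item there are an elliptic curve $E$, a non-torsion point $P_0\in E(\ol K)$ and an isogeny $A'\to E^h$ which maps $\Lambda$ into $(\End(E)P_0)^h$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each simple factor $A_i$ of $A'$, the $\QQ$-linear map
$$\Hom(A',A_i)\otimes\QQ\longrightarrow A_i(\ol K)\otimes\QQ,\qquad\lambda\longmapsto\lambda\gamma$$
has rank equal to that of $\Hom(\gen\gamma,A_i)$. This map depends linearly on $\gamma$. Hence the multiplicity of $A_i$ in $\gen\gamma$, and with it $\dim\gen\gamma$, is maximal for general $\gamma$. If (1) fails, $\gen\gamma$ is therefore an elliptic curve for every nonzero $\gamma\in\Lambda_\QQ$.

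Suppose that $\gamma,\delta$ are nonzero and $\gen\gamma\neq\gen\delta$. Addition is then an isogeny from $\gen\gamma\times\gen\delta$ onto its image. Since $\gen{\gamma+\delta}$ is a curve, $(\gamma,\delta)$ generates a curve in $\gen\gamma\times\gen\delta$. This curve projects onto both factors. So $\delta$ is the image of $\gamma$ under an element of $\Hom(\gen\gamma,\gen\delta)\otimes\QQ$.

By density there are nonzero $\gamma_1,\gamma_2$ with $\gen{\gamma_1}\neq\gen{\gamma_2}$. Every $\gen\delta$ differs from at least one of these two curves. Putting $E=\gen{\gamma_1}$, we obtain $\Lambda_\QQ\subseteq(\Hom(E,A')\otimes\QQ)\gamma_1$. By density again, $A'$ is isogenous to $E^h$. Let $P_0\in E(\ol K)$ represent a nonzero multiple of $\gamma_1$. A sufficiently divisible multiple of any isogeny $A'\to E^h$ then satisfies (2).
\end{proof}

\noindent\textbf{Condition (2) is necessary}\medskip

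\noindent Suppose that $u$, $E$ and $P_0$ exist. Choose a finite cover $B'\to B$ over whose function field they are defined. Then $E$ extends to an elliptic scheme $\CE\to B'$, and $u$ extends to $\CA_{B'}\to\CE^2$.

Since $P_0$ is nonconstant, its Betti coordinates are not locally constant, by Manin's theorem of the kernel \cite{Man}. Their differential at $t$ is a complex linear map $T_tB'\to\Lie(\CE_t)$. So it is invertible at some point, and the Betti coordinates of $P_0$ cover an open square in $\RR^2$. Fix a prime $p$ such that the side of this square exceeds $2/p$.

Let $\CZ$ be the image in $\CA$ of $u^{-1}(\CE^2[p]\setminus\{0\})$, where $\{0\}$ denotes the zero section. It is closed of codimension $2$, and the zero section of $\CA$ misses it.

Let $\gamma\in\Gamma$ with $u(\gamma)\neq0$. Write $u(\gamma)=p^k\psi(P_0)$, where $\psi\colon E\to E^2$ is not divisible by $p$. On Betti coordinates, $\psi$ is an integer matrix which is nonzero modulo $p$. Our square contains three points $p^{-k-1}w$ with $w$ of the form $w_0$, $w_0+(1,0)$, $w_0+(0,1)$ and $w_0\in\ZZ^2$. For at least one of them, $\psi w\not\equiv0$ modulo $p$. At the corresponding point $t\in B'$, the value $u(\gamma)(t)$ has order exactly $p$. So $\gamma$ meets $\CZ$.

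The elements of $\Gamma$ which miss $\CZ$ thus form a nonempty subset of $\ker u$, and (1) fails.\medskip

\noindent\textbf{Condition (2) is sufficient}\medskip

\noindent Assume (2), and suppose that some element of $\Gamma$ misses $\CZ$. After translating $\CZ$, we may assume that this element is $0$. Put $Z=\CZ_{\ol K}$. It has codimension at least $2$ in $A_{\ol K}$, and $0\notin Z$.

We will use the following consequence of density several times. If $H'$ is a proper abelian subvariety of $A_{\ol K}$, then $\{\gamma\in\Gamma_\QQ:\gen\gamma\subseteq H'\}$ is a proper linear subspace.\medskip

\noindent\textbf{Step 1.} We choose a general element. Let $\CL$ be the union of the finite sets given by Theorem \ref{kirby} for the components of $Z$. Let $\CL_0$ be the finite set of abelian subvarieties $H_0$ such that some translate of $H_0$ is a maximal coset in $Z$. Each $H_0\in\CL_0$ has codimension at least $2$. We say that $H_0$ is of the first type if Lemma \ref{rankone}(1) holds for the image of $\Gamma$ in $A_{\ol K}/H_0$, and of the second type otherwise.

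Let $H_0$ be of the second type. By condition (2), the point $P_0$ in Lemma \ref{rankone}(2) is constant. So there are a complex elliptic curve $E_0$ and a surjective homomorphism
$$u\colon A_{\ol K}\longrightarrow(E_0^h)_{\ol K},\qquad(\ker u)^\circ=H_0,\qquad u(\Gamma)\subseteq E_0^h(\CC).$$
The closed set $Z'=u(\{x:x+H_0\subseteq Z\})$ has dimension at most $h-2$. Spread it out over a finite cover of $B$ and project to $E_0^h$. The image has dimension at most $h-1$. Hence there is a proper closed subset $V\subseteq E_0^h$, defined over $\CC$, with $0\in V$ and $Z'\subseteq V_{\ol K}$.

For general $P\in\Gamma_\QQ$, the abelian subvariety $H=\gen P$ has the following properties:
\begin{enumerate}[label=(\roman*)]
\item $H$ is not contained in any member of $\CL$;
\item for each $H_0$ of the first type, the image of $H$ in $A_{\ol K}/H_0$ has dimension at least $2$;
\item for each $H_0$ of the second type, $u(H)\not\subseteq V_{\ol K}$.
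\end{enumerate}
For (iii) we use Theorem \ref{bogomolov}, by which $V$ contains only finitely many maximal abelian subvarieties. Replacing $P$ by a multiple, we may assume that $P\in\Gamma\cap H$. Then $H$ is defined over $K$, and $P$ is a nondegenerate point of $H$. Let $\CH\subseteq\CA$ be the abelian subscheme extending $H$.\medskip

\noindent\textbf{Step 2.} We show that each prime divisor $\CY$ of $\CH$ contained in $\CZ$ is met by at most one multiple of $P$. The divisor $\CY$ is not a fibre, since $0$ misses $\CZ$. Let $Y$ be a component of $\CY_{\ol K}$, and let $Z_1$ be a component of $Z$ containing it. As $H\not\subseteq Z$, the set $Y$ is a component of $Z_1\cap H$. Moreover,
$$\dim Y=\dim H-1>\dim Z_1+\dim H-g.$$
By Theorem \ref{kirby}, $Y$ lies in a translate of some $H'\in\CL$. By (i), it follows that $Y$ lies in a proper coset of $H$. So $Y$ is itself a coset of codimension one in $H$.

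Choose a maximal coset $a+H_0\subseteq Z$ containing $Y$. The image of $H$ in $A_{\ol K}/H_0$ has dimension at most one. By (ii), $H_0$ is of the second type. Let $u$ and $V$ be attached to it. By (iii), $u(P)\in E_0^h(\CC)$ is not torsion, and $u(H)$ is an elliptic curve over $\CC$ which meets $V$ in a finite set. Since $u(Y)\subseteq u(H)\cap V_{\ol K}$, the image $u(Y)$ is a single point $c\in E_0^h(\CC)$.

Over a suitable finite cover of $B$, the map $u$ is therefore equal to $c$ on the closure of $Y$, and this closure maps onto $\CY$. If $nP$ meets $\CY$, then $n\,u(P)=c$. This determines $n$.\medskip

\noindent\textbf{Step 3.} Let $\CZ_1$ be the union of the components of $\CZ\cap\CH$ which have codimension at least $2$ in $\CH$. By Corollary \ref{silverman}, applied to $\CH$ with $Q=0$, infinitely many multiples of $P$ miss $\CZ_1$. By Step 2, all but finitely many of them miss $\CZ$. They are Zariski dense in $H$, by Theorem \ref{faltings}.

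Let $X\subseteq A$ be the Zariski closure of the set of elements of $\Gamma$ which miss $\CZ$. We have shown that $\gen P\subseteq X$ for general $P\in\Gamma_\QQ$. Suppose that $X\neq A$. By Theorem \ref{bogomolov}, the abelian subvarieties contained in $X_{\ol K}$ then lie in finitely many proper abelian subvarieties of $A_{\ol K}$. None of these contains $\gen P$ for general $P$, a contradiction. Hence $X=A$, and Theorem \ref{main} is proved.\qed

\end{document}
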